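# Semi-simplicial types are not definable in homotopy type theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each numeral $n$, homotopy type theory has a type $\mathrm{SST}_n$ of $n$-truncated semi-simplicial types. Whether these types can be defined uniformly in $n$ has been open since 2012. We prove that they cannot: every closed type has only finitely many of the $\mathrm{SST}_n$ as provable retracts. It follows that the theory cannot interpret its own syntax, even for the fragment with one universe. We also show that no closed type classifies $(\infty,1)$-categories in all presheaf $\infty$-toposes.

## 1. Introduction

In this paper, **HoTT** means intensional Martin-Löf type theory with the following features.

- It has $\Pi$, $\Sigma$ and $1$ with their $\eta$-rules, identity types, $0$, $+$, $\mathbb N$ and W-types.
- It has homotopy pushouts, which compute judgmentally on points and propositionally on paths.
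- It has cumulative universes $\mathcal U_0:\mathcal U_1:\cdots$, strictly closed under these type formers.
- It assumes function extensionality, univalence and propositional resizing.

See [HoTT] for the rules. Spheres, truncations and set quotients can be constructed in this theory [Rij]. As usual, we identify the syntax with the initial category with attributes carrying this structure.

Let $\Delta_+$ be the category of nonempty finite ordinals and order-preserving injections. The closed type $\mathrm{SST}_n$ consists of tuples $(A_0,\dots,A_n)$ with
$$A_0:\mathcal U_0,\qquad A_1:A_0\times A_0\to\mathcal U_0,\qquad\dots,\qquad A_n:M_n(A_0,\dots,A_{n-1})\to\mathcal U_0 .$$
Here $M_n$ is the type of boundaries of $n$-simplices, an iterated $\Sigma$-type with one entry for each proper face. In the language of Kapulkin and Lumsdaine [KL1], these tuples are the small Reedy types of shape $\Delta_{+,\le n}^{\mathrm{op}}$, and $M_n$ is the matching object.

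### Previous results

Shulman [Sh1] and Kapulkin–Lumsdaine [KL1] develop Reedy diagrams over any inverse category given in the metatheory. The *problem of semi-simplicial types* asks whether this can be done inside the theory: is there a term $F:\mathbb N\to\mathcal U_1$ with $F(n)\simeq\mathrm{SST}_n$ for each numeral $n$? Voevodsky and others raised it in 2012–13 [IAS]. It is the standard test of whether HoTT can express infinite towers of coherences.

Positive answers are known in other theories. They use uniqueness of identity proofs [Her], a strict equality together with assumptions on the natural numbers [ACK, ACKS], or new modal primitives [KS]. For HoTT itself, Altenkirch [Alt] records the problem as open in October 2026. I know of no earlier impossibility theorem.

The companion paper [KL2] conjectures that type theories are the internal languages of suitable $\infty$-categories. See [KSz] for finite limits, [Ch2] for dependent products, and the recent preprints [Pet, ILC] for univalent universes. We do not use these results. Our theorems concern what this language can express.

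### New results

Write $A\lhd S$ for the type $\sum_{i:A\to S}\sum_{r:S\to A}(r\circ i=\mathrm{id})$, and $\|-\|$ for propositional truncation.

**Theorem A.** *For every closed type $S$ of HoTT, there are only finitely many $n$ such that $\|\mathrm{SST}_n\lhd S\|$ has a closed term.*

**Corollary B.**

1. *There is no closed term $F:\mathbb N\to\mathcal U_j$ such that HoTT proves $\|F(n)\simeq\mathrm{SST}_n\|$ for every numeral $n$, or even for infinitely many.*
2. *There is no closed type of untruncated semi-simplicial types. Precisely, no closed type admits a split surjection onto every $\mathrm{SST}_n$.*
3. *There is no closed term $I:\mathbb N\to\mathcal U_j$ whose values at numerals include, up to provable equivalence, all closed types built from $1$, $\Sigma$, $\Pi$ and $\mathcal U_0$.*

Part 1 answers the problem negatively. It requires no uniformity or compatibility of the equivalences. Part 3 answers negatively Shulman's question of whether HoTT can "eat itself" [Sh2].

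**Theorem C.** *There are presheaf $\infty$-toposes $\mathcal E_m$ for $m\ge2$, each with a model of HoTT whose universes are the usual object classifiers, with the following property. For every closed type $S$ and all sufficiently large $m$, some small complete Segal object in a slice of $\mathcal E_m$ is not a pullback of any simplicial object over the interpretation of $S$.*

Thus no closed type classifies small $(\infty,1)$-categories, or small simplicial types, in all these models.

The toposes $\mathcal E_m$ are not Boolean, and we make no claim about HoTT with excluded middle. We also do not treat cubical type theories or arbitrary schemas of higher inductive types.

### Method

A fully coherent symmetry of an $\infty$-topos fixes everything defined by universal properties. We construct a symmetry of $\mathcal E_m$ that is coherent only up to dimension $m-1$, and that acts nontrivially on $\mathrm{SST}_{m-1}$ (§§2–4). In the reduced product of the $\mathcal E_m$ it becomes fully coherent, and its fixed points give a model of HoTT (§§5–6). Each closed type is therefore fixed for all large $m$.

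The construction rests on the Kan–Thurston theorem [KT] and on the classical fact that acyclic maps are epimorphisms (see [BJR]). Reduced products were used to build models of HoTT by Rasekh [Ras]. Their use in turning asymptotic statements about $\infty$-categories into exact ones follows Barthel–Schlank–Stapleton [BSS].

### Conventions

We work in ZFC with a proper class of inaccessible cardinals, and fix inaccessibles $\kappa_0<\kappa_1<\dots<\kappa$. An $\infty$-category is a quasi-category. We write $\mathcal S$ for the $\infty$-category of $\kappa$-small spaces, and $\mathcal C^\simeq$ for the maximal Kan complex in $\mathcal C$. Ordinary categories are identified with their nerves, and $S^2=\Delta^2/\partial\Delta^2$.

Outside §6, limits, fibres and naturality are meant in the $\infty$-categorical sense. For any simplicial set $J$, we use the equivalence between functors $J\to\mathcal S$ and left fibrations over $J$ [HTT, §2.2]. A *section* of such a functor is a section of its left fibration.

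## 2. A diagram of acyclic maps

A map of spaces is *acyclic* if all its fibres have the integral homology of a point. Acyclic maps are closed under pullback and, by the Serre spectral sequence, under composition. A map $X\to Y$ is an *epimorphism* if $\mathrm{Map}(Y,A)\to\mathrm{Map}(X,A)$ is an inclusion of components for every $A$.

We use the **Kan–Thurston theorem** [KT]: every pointed connected space receives a pointed acyclic map from a connected aspherical space.

**Lemma 2.1.** *Acyclic maps are epimorphisms. The pullback square of two acyclic maps with a common target is a pushout.*

*Proof.* The fibres of the codiagonal $Y\sqcup_XY\to Y$ are the suspensions of the fibres of $X\to Y$. For a pullback square, the fibres of the comparison map out of the pushout are the joins of the fibres of the two maps. Suspensions and joins of acyclic spaces are acyclic and simply connected, hence contractible. ∎

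Fix $m\ge2$ until the end of §4. Let $P_0$ be the poset of nonempty subsets of $\top=\{0,\dots,m\}$. Put
$$P^-=P_0\setminus\{\top\},\qquad P=P_0\cup\{\infty\},$$
where $\infty$ is a new greatest element. The poset $P$ has binary joins.

For $c\in P_0$, let $Q(c)=\Delta^c\cap\partial\Delta^m$. This is a simplex if $c\ne\top$, and an $(m-1)$-sphere if $c=\top$. Let $B(c)$ be the pointed space underlying the reduced free simplicial abelian group on $S^3\wedge Q(c)_+$. Set $Q(\infty)=B(\infty)=*$, and put
$$G=\Omega^3B:P\to\mathcal S .$$
Each $B(c)$ is connected. On $P_0$ we have $G\simeq\mathbb Z[Q]$, so $\pi_0G(\top)=\mathbb Z$.

**Lemma 2.2.**

1. *$G$ has a section $\omega$ over $\mathrm{sk}_{m-1}P$ such that $\omega_\top$ generates $\pi_0G(\top)$.*
2. *The map $\pi_0\lim_{P_0}G\to\pi_0G(\top)$ is zero.*

*Proof.* (1) For a left fibration, the space of extensions of a section from $\partial\Delta^j$ to $\Delta^j$ is a $j$-fold iterated path space in the fibre over the last vertex. All values of $Q$ are $(m-2)$-connected, so $Q$ has a section over $\mathrm{sk}_{m-1}P$. Compose it with the Hurewicz map $Q\to G$.

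(2) The diagram $c\mapsto\Delta^c$ on $P_0$ is projectively cofibrant and objectwise contractible. A point of the limit is therefore represented by a strictly natural map $\Delta^c\to\mathbb Z[Q(c)]$.

On normalized chains this gives a chain map $\phi:C_*(\Delta^m)\to C_*(\partial\Delta^m)$ preserving the subcomplex of each proper face. Hence $\phi[c]=r_c[c]$ for $c\neq\top$ and some integers $r_c$, while $\phi[\top]=0$. The equation $\partial\phi=\phi\partial$ gives $r_c=0$ for all $c$, by downward induction. ∎

**Lemma 2.3.** *There is a diagram $K$ of pointed $\kappa_0$-small spaces on $P$, with structure maps $k_{cs}:K(c)\to K(s)$ and a natural action of $\Omega B$, satisfying the following.*

1. *$K(\infty)=*$, and the orbit map $\Omega B\to K$ of the base point induces an equivalence $G\simeq\Omega^2K$.*
2. *Every $k_{cs}$ is an epimorphism.*
3. *For every $f:K(c)\to A$, there is a greatest $s\ge c$ such that $f$ factors through $k_{cs}$. Call it the* support *$\sigma(f)$.*
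4. *If $c'\le c$, then $\sigma(f\circ k_{c'c})=\sigma(f)$.*

*Proof.* For a diagram $D$ and an upward closed set $J\subseteq P$, write $D_J=\lim_JD$. We construct a pointed diagram $T$ of aspherical spaces and a map $T\to B$ such that all the maps
$$T(c)\longrightarrow B(c)\times_{B_{>c}}T_{>c}\tag{1}$$
are acyclic.

Start with $T(\infty)=*$ and work downwards. Extending the diagram to $c$ amounts to choosing the map (1). Adding the elements above $c$ one at a time expresses $T_{>c}\to B_{>c}$ as a composite of pullbacks of earlier maps (1). So this map is acyclic, and the target of (1) is connected. The Kan–Thurston theorem now supplies $T(c)$, which we may take $\kappa_0$-small.

Let $K$ be the fibre of $T\to B$, with its usual action of $\Omega B$. Since $\Omega^2T$ is contractible, statement 1 holds.

The map $K(c)\to K_{>c}$ is a pullback of (1). Adding elements one at a time again shows that
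$$K_J\to K_{J'}\text{ is acyclic for all upward closed }J'\subseteq J.\tag{2}$$
Since $K(c)=K_{\ge c}$, every $k_{cs}$ is acyclic. This gives statement 2.

For statement 3, suppose that $f$ factors through $f_1:K(s_1)\to A$ and $f_2:K(s_2)\to A$. Let $J$ be the set of elements above $s_1$ or above $s_2$. Then
$$K_J=K(s_1)\times_{K(s_1\vee s_2)}K(s_2).$$
By (2), the map $K(c)\to K_J$ is an epimorphism, so $f_1$ and $f_2$ agree on $K_J$. By Lemma 2.1 this pullback square is a pushout. Hence $f$ factors through $K(s_1\vee s_2)$. As $P$ is finite, a greatest $s$ exists.

For statement 4, put $s=\sigma(fk_{c'c})$. Clearly $s\ge\sigma(f)\ge c$. Write $fk_{c'c}\simeq gk_{cs}k_{c'c}$ and cancel the epimorphism $k_{c'c}$. This gives $s\le\sigma(f)$. ∎

## 3. A partially coherent symmetry

Define $R:\mathcal S\to\mathrm{Fun}(P^{\mathrm{op}},\mathcal S)$ by
$$R(A)(c)=\mathrm{Map}(K(c),A).$$
Its left adjoint sends the representable presheaf $h_c$ to $K(c)$. Let $\mathcal E=\mathcal E_m$ be the comma $\infty$-category of triples
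$$(X,A,\xi),\qquad X\in\mathrm{Fun}(P^{\mathrm{op}},\mathcal S),\quad A\in\mathcal S,\quad\xi:X\to RA .$$

The functors sending a triple to $X(c)$ or to $A$ preserve colimits and are jointly conservative. They are corepresented by $(h_c,K(c),\mathrm{id})$ and $(\emptyset,*)$. Hence $\mathcal E$ is the $\infty$-category of presheaves on these finitely many objects [HTT, 5.1.6.11]. The mapping spaces between these objects are $\kappa_0$-small. The terminal object $(h_\infty,*)$ is one of them, so it is representable.

Regard $\omega_s$ as a pointed map $S^2\to\Omega B(s)$. Through the action, it gives a family $\omega_s(z)$ of automorphisms of $K(s)$, indexed by $z\in S^2$.

**Lemma 3.1.** *Let $R'$ be the restriction of $R$ to $\mathrm{sk}_{m-1}\mathcal S$. There is a map $\tau:S^2\to\mathrm{Map}(R',R')$, based at the identity, with the following values. If $f=gk_{cs}\in R(A)(c)$ and $s=\sigma(f)$, then*
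$$\tau(z)(f)\simeq g\circ\omega_s(z)\circ k_{cs}\tag{3}$$
*as pointed maps of $z\in S^2$.*

*Proof.* Let $\mathcal L\to P^{\mathrm{op}}\times\mathcal S$ be the left fibration of $R$. Its objects are triples $(c,A,f)$ with $f:K(c)\to A$.

*Step 1: factorization through the support is functorial.* Let $K\downarrow\mathcal S$ be the comma $\infty$-category of triples $(s,A,g:K(s)\to A)$. Let
$$\mathcal H\subseteq P^{\mathrm{op}}\times(K\downarrow\mathcal S)$$
be the full subcategory of those $(c,s,A,g)$ with $c\le s$ and $\sigma(g)=s$. On $\mathcal H$, the maps $k_{cs}$ form a natural point of $\mathrm{Map}(K(c),K(s))$. So there is a functor over $P^{\mathrm{op}}\times\mathcal S$,
$$\rho:\mathcal H\to\mathcal L,\qquad(c,s,A,g)\mapsto(c,A,gk_{cs}).$$
It is essentially surjective by Lemma 2.3(3,4).

To see that it is fully faithful, take objects $(c,s,A,g)$ and $(c',s',A',g')$. Compare the fibres of the two mapping spaces over given $c'\le c$ and $u:A\to A'$.

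- In $\mathcal L$, the fibre is the space of paths $ugk_{c's}\simeq g'k_{c's'}$. It is empty unless $s\le s'$, because $g'k_{c's'}$ has support $s'$.
- In $\mathcal H$, the fibre is empty unless $s\le s'$. In that case it is the space of paths $ug\simeq g'k_{ss'}$.

When $s\le s'$, the comparison is restriction along the epimorphism $k_{c's}$, so it is an equivalence. Thus $\rho$ is an equivalence. In particular, the support is a functor $\sigma:\mathcal L\to P$.

*Step 2: the action.* The action of $\Omega B$ on $K$ gives a natural transformation of functors on $\mathcal H$,
$$\Omega B(s)\to\mathrm{Map}(K(c),A),\qquad\gamma\mapsto g\circ\gamma\circ k_{cs}.$$
It sends the base point to $gk_{cs}$. Apply $\Omega^2$ and transport along $\rho$. This gives a natural transformation $G\circ\sigma\to D$ on $\mathcal L$, where
$$D(c,A,f)=\Omega^2\bigl(\mathrm{Map}(K(c),A),f\bigr).$$

*Step 3: restriction to the skeleton.* Let $\mathcal L'\subseteq\mathcal L$ be the preimage of $P^{\mathrm{op}}\times\mathrm{sk}_{m-1}\mathcal S$. In any simplex of $\mathcal L'$, at most $m-1$ of the edges between consecutive vertices have nondegenerate image in $\mathcal S$. Along each of the others, $\sigma$ is constant by Lemma 2.3(4). Therefore
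$$\sigma(\mathcal L')\subseteq\mathrm{sk}_{m-1}P .$$
So $\omega$ pulls back to a section of $G\circ\sigma$ over $\mathcal L'$, and this gives a section of $D$ over $\mathcal L'$.

The functor $D$ records the fibres of the evaluation map $R^{S^2}\to R$. A section of $D$ over $\mathcal L'$ is thus a section of $(R')^{S^2}\to R'$. Its transpose is $\tau$, and (3) holds by construction. ∎

**Proposition 3.2.** *There is a simplicial map*
$$\Theta_m:\mathrm{sk}_{m-1}\mathcal E\times S^2\to\mathcal E$$
*which is the inclusion at the base point of $S^2$. On each object it is given, up to pointed homotopy, by $\Theta_m((X,A,\xi),z)=(X,A,\tau(z)\circ\xi)$.*

*Proof.* Put $J=\mathrm{sk}_{m-1}\mathcal E$. An object of $\mathrm{Fun}(J,\mathcal E)$ is a triple $(X,A,\xi)$ of two $J$-diagrams and a natural transformation. For the inclusion $J\subseteq\mathcal E$, the diagram $A$ lands in $\mathrm{sk}_{m-1}\mathcal S$, where $\tau$ is defined. The formula therefore defines an element of $\pi_2(\mathrm{Fun}(J,\mathcal E)^\simeq)$ based at the inclusion. Let $\Theta_m$ represent it. ∎

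For $E\in\mathcal E$, define
$$\theta_E=[\Theta_m(E,-)]\in\pi_2(\mathcal E^\simeq,E).$$
Since $\Theta_m$ is defined on edges, the vanishing of $\theta_E$ depends only on the equivalence class of $E$.

## 4. The symmetry detects semi-simplicial objects

Define $Y:P_0\to\mathcal E$ by
$$Y_c=(h_c\sqcup h_\infty,\;K(c),\;\xi_c),$$
where $\xi_c$ corresponds to the identity of $K(c)$ and to the base point $K(\infty)=*\to K(c)$. Put $Z=Y_\top$.

**Lemma 4.1.** *We have $\theta_Z\ne0$, but evaluation at $\top$ induces the zero map*
$$\pi_2(\mathrm{Fun}(P_0,\mathcal E)^\simeq,Y)\to\pi_2(\mathcal E^\simeq,Z).$$

*Proof.* Let $J$ be $P_0$ or $\{\top\}$. The $J$-diagram $c\mapsto h_c\sqcup h_\infty$ has a contractible space of automorphisms. Indeed it is set-valued, and $h_c$ and $h_\infty$ are non-isomorphic connected subterminal presheaves.

By adjunction, a diagram $J\to\mathcal E$ with this first component consists of a diagram $A:J\to\mathcal S$, a transformation $\phi:K|_J\to A$, and a point $a\in\lim_JA$. Those with $\phi$ invertible form a union of components of $\mathrm{Fun}(J,\mathcal E)^\simeq$. The map $(A,\phi,a)\mapsto\phi^{-1}(a)$ identifies this union with $\lim_JK$, compatibly with restriction in $J$.

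The map in the statement is therefore $\pi_2\lim_{P_0}K\to\pi_2K(\top)$. It is zero by Lemmas 2.3(1) and 2.2(2).

The space $K(\top)$ is not contractible, since $\pi_2K(\top)=\mathbb Z$. So its identity map has support $\top$. The base point $K(\infty)\to K(\top)$ has support $\infty$, and $\omega_\infty$ is trivial. By (3), the family $\Theta_m(Z,z)$ has $\phi=\omega_\top(z)$ and $a=*$. It corresponds to $z\mapsto\omega_\top(z)^{-1}(*)$, which is a generator of $\pi_2K(\top)$. ∎

Regard a diagram $D:I\to\mathcal E_{/Z}$ as a diagram on the cone $I^\rhd$ with value $Z$ at the cone point. Call $D$ **obstructed** if
$$\pi_2(\mathrm{Fun}(I^\rhd,\mathcal E)^\simeq,D)\to\pi_2(\mathcal E^\simeq,Z)$$
is zero. Since $P_0=(P^-)^\rhd$, Lemma 4.1 says that $Y:P^-\to\mathcal E_{/Z}$ is obstructed.

**Lemma 4.2.** *If an obstructed diagram $D$ is the pullback of a diagram $D':I\to\mathcal E_{/S}$ along a map $\chi:Z\to S$, then $\theta_S\neq0$.*

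*Proof.* Applying $\Theta_m$ to the edge $\chi$ gives a morphism $\Theta_m(Z,-)\to\Theta_m(S,-)$ in $\mathrm{Fun}(S^2,\mathcal E)$. It equals $\chi$ at the base point.

Suppose that $\theta_S=0$. Then the target is equivalent, relative to the base point, to the constant family at $S$. Pull back the constant family $D'$ along this morphism. The result is an $S^2$-family of $I^\rhd$-diagrams, based at $D$, whose value at the cone point is $\Theta_m(Z,-)$. Since $D$ is obstructed, $\theta_Z=0$. This contradicts Lemma 4.1. ∎

**Proposition 4.3.** *There are obstructed diagrams of $\kappa_0$-small objects*
$$D^{\mathrm{ss}}:\Delta_{+,\le m-1}^{\mathrm{op}}\to\mathcal E_{/Z},\qquad D^{\mathrm{cat}}:\Delta^{\mathrm{op}}\to\mathcal E_{/Z},$$
*where $D^{\mathrm{cat}}$ is a complete Segal object.*

*Proof.* We use two operations that preserve obstructed diagrams.

(a) Let $q:J\to I$ be a discrete opfibration with finite fibres. Left Kan extension along $q$ is given by $(q_!D)_i=\coprod_{qj=i}D_j$. The functor $q^\rhd$ is also a discrete opfibration, and it induces an equivalence
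$$\mathrm{Fun}(J^\rhd,\mathcal E)\simeq\mathrm{Fun}(I^\rhd,\mathcal E)_{/q^\rhd_!1}.$$
For spaces this follows from the description of functors as left fibrations. For presheaves it follows objectwise.

The object $q^\rhd_!1$ is set-valued. Hence $\mathrm{Fun}(J^\rhd,\mathcal E)^\simeq\to\mathrm{Fun}(I^\rhd,\mathcal E)^\simeq$ has discrete fibres and induces isomorphisms on $\pi_2$. It commutes with evaluation at the cone point. So if $D$ is obstructed, then so is $q_!D$.

(b) Let $\ell:J'\to J$ be an $\infty$-categorical localization. Restriction along $\ell$ is fully faithful on diagrams in every slice of $\mathcal E$. So $\mathrm{Fun}(J^\rhd,\mathcal E)^\simeq\to\mathrm{Fun}(J'^\rhd,\mathcal E)^\simeq$ is an inclusion of components, as one checks fibrewise over $\mathcal E^\simeq$. Thus if $D$ is obstructed, then so is $\ell^*D$.

Sending $c$ to the ordered set $\top\setminus c$ defines a discrete opfibration $q:P^-\to\Delta_{+,\le m-1}^{\mathrm{op}}$. Put $D^{\mathrm{ss}}=q_!Y$.

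Next let $J'$ be the opposite of the category of simplices of $P^-$. The projection $q':J'\to\Delta^{\mathrm{op}}$ is a discrete opfibration with finite fibres. The first-vertex functor $\ell:J'\to P^-$ is a localization [Cis, §7.3]. Put $D^{\mathrm{cat}}=q'_!\ell^*Y$, so that
$$D^{\mathrm{cat}}_k=\coprod_{c_0\le\dots\le c_k}Y_{c_0}.$$
Objectwise and fibrewise over $Z$, this is the Rezk nerve of the $\infty$-category of elements of $Y$. It is therefore a complete Segal object. ∎

## 5. The countermodel

In this paper, an **elementary topos** is an $\infty$-category $\mathcal C$ with an increasing sequence of classes of maps, called the maps of *level* $0,1,2,\dots$, satisfying the following.

- **(E1)** $\mathcal C$ has finite limits, finite colimits and dependent products.
- **(E2)** For all $B\to A\to\Gamma$, the endofunctors $E\mapsto\sum_{a:A}E^{B(a)}$ and $E\mapsto\Gamma\sqcup E$ of $\mathcal C_{/\Gamma}$ have initial algebras. These are stable under base change.
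- **(E3)** The maps of level $i$ contain the equivalences. They are closed under pullback, composition and diagonals, and under the constructions in (E1) and (E2) in each slice.
- **(E4)** The $\infty$-category of level $i$ maps and cartesian squares has a terminal object $u_i:\tilde U_i\to U_i$, and $U_i\to1$ has level $i+1$.
- **(E5)** Every monomorphism has level $0$.

A functor is **logical** if it preserves the constructions in (E1) and (E2), the levels, and the maps $u_i$.

Each $\mathcal E_m$ is an elementary topos, where level $i$ means that the fibres are objectwise $\kappa_i$-small. The $u_i$ are the usual object classifiers [HTT, §6.1.6]. Initial algebras are obtained by transfinite iteration, which commutes with base change. Over a representable base and for data of level $i$, the iteration converges below $\kappa_i$, so the result has level $i$.

**Lemma 5.1.** *The limit of a diagram of elementary toposes and logical functors is an elementary topos. A functor into it is logical if and only if all its components are. The colimit of a filtered such diagram is an elementary topos, and the insertions are logical.*

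*Proof.* In a limit, give a map level $i$ if all its components have level $i$. In a filtered colimit, give it level $i$ if it comes from a map of level $i$.

Suppose that the $\infty$-categories in a diagram have initial objects, preserved by the transition functors. Then the limit has an initial object, which is detected componentwise. If the diagram is filtered, the colimit has an initial object, preserved by the insertions. Both facts hold because mapping spaces commute with these limits and colimits. The same is true of terminal objects.

Each piece of required structure is an initial or terminal object of an auxiliary $\infty$-category. In order, these are:

- the cones or cocones on a finite diagram;
- the comma category $f^*\downarrow B$, for the dependent product $\Pi_fB$;
- the algebras for an endofunctor in (E2);
- the level $i$ maps and cartesian squares.

Each depends on a finite diagram of parameters. Each is built by finite limits and finite cotensors of $\infty$-categories from $\mathcal C$, its levels, and structure earlier in the list. Its formation therefore commutes with limits and filtered colimits along logical functors, and the preceding paragraph applies.

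The remaining conditions say that certain maps are equivalences or have a given level. They are checked componentwise in a limit, and at some stage in a filtered colimit. ∎

Form the reduced product
$$\mathcal E_\infty=\operatorname*{colim}_k\prod_{m\ge k}\mathcal E_m$$
as a colimit of simplicial sets. Being filtered, this is also a colimit of $\infty$-categories. So $\mathcal E_\infty$ is an elementary topos.

An $n$-simplex of $\mathcal E_\infty$ is the germ of a sequence $(x_m)$ of $n$-simplices, and $x_m$ lies in $\mathrm{sk}_{m-1}\mathcal E_m$ whenever $m>n$. The formula $((x_m),z)\mapsto(\Theta_m(x_m,z))$ therefore defines a simplicial map on **all** of $\mathcal E_\infty\times S^2$. We obtain a functor
$$\Theta:\mathcal E_\infty\to\mathrm{Fun}(S^2,\mathcal E_\infty).$$

The target is the limit of a constant diagram indexed by $S^2$. The component of $\Theta$ at the only vertex of $S^2$ is the identity. By Lemma 5.1, $\Theta$ is logical, and so is the constant-diagram functor. Define $\mathcal N$ to be the pullback of $\infty$-categories
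$$\begin{array}{ccc}\mathcal N&\longrightarrow&\mathcal E_\infty\\ \downarrow&&\downarrow{\scriptstyle\mathrm{const}}\\ \prod_{m\ge2}\mathcal E_m&\xrightarrow{\ \Theta\circ\mathrm{germ}\ }&\mathrm{Fun}(S^2,\mathcal E_\infty).\end{array}$$
For $S\in\mathcal N$, write $S_m$ for its image in $\mathcal E_m$.

**Proposition 5.2.**

1. *$\mathcal N$ is an elementary topos, and the projections $\mathcal N\to\mathcal E_m$ are logical.*
2. *For each $m$ there is an object $e_m$ with $\mathcal N_{/e_m}\simeq\mathcal E_m$. This equivalence respects levels and identifies pullback to $e_m$ with the projection.*
3. *For every $S\in\mathcal N$, we have $\theta_{S_m}=0$ for all sufficiently large $m$.*

*Proof.* (1) This is Lemma 5.1.

(2) Take the sequence that is terminal at $m$ and initial elsewhere. Its germ is initial, so it lifts to an object $e_m$ of $\mathcal N$. Slices commute with limits of $\infty$-categories, and the slice of an elementary topos over its initial object is trivial. This gives the claim.

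(3) Let $\bar S$ be the germ of $(S_m)$. By the definition of $\mathcal N$, the map $\Theta(\bar S):S^2\to\mathcal E_\infty^\simeq$ is homotopic to a constant map. Its class is the germ of $(\theta_{S_m})$ in
$$\pi_2(\mathcal E_\infty^\simeq,\bar S)=\operatorname*{colim}_k\prod_{m\ge k}\pi_2(\mathcal E_m^\simeq,S_m).$$
So this germ is zero. ∎

## 6. Interpreting the type theory

**Proposition 6.1.** *Every elementary topos $\mathcal C$ gives a model of HoTT. Up to equivalence, it interprets contexts as objects of $\mathcal C$, types in $\mathcal U_i$ as maps of level $i$, and terms as sections. It interprets $\mathcal U_i$ by $u_i$, and $\Sigma$, $\Pi$ and identity types by composition, dependent products and diagonals.*

We work inside presheaves on $\mathcal C$, an approach also taken by Cherradi [Ch1]. We include the proof because we need strict cumulativity and judgmental computation rules for inductive types.

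*Proof.* Choose a simplicial category presenting $\mathcal C$. Let $\mathcal M$ be its category of simplicial presheaves, of unrestricted size, with the injective model structure. It presents the presheaf $\infty$-topos $\widehat{\mathcal C}$. The Yoneda embedding $y:\mathcal C\to\widehat{\mathcal C}$ preserves finite limits and dependent products. Call a map *representable* if its homotopy pullback to each $yX$ is equivalent to an object in the image of $y$.

We use the following results of Shulman [Sh3, §§5, 6, 8].

- $\mathcal M$ is a right proper, simplicially locally cartesian closed model category whose cofibrations are the monomorphisms. Its fibrations interpret $1$, $\Sigma$, $\Pi$ and identity types with function extensionality. Identity types are given by fibrewise simplicial path objects.
- For each sufficiently large inaccessible $\lambda$, there is a univalent fibration $\tilde{\mathbb V}_\lambda\to\mathbb V_\lambda$ with $\lambda$-small fibres and fibrant base.
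- This fibration satisfies *realignment*. Given a fibration $E\to\Gamma$ with $\lambda$-small fibres and a subobject $\Gamma'\subseteq\Gamma$, every cartesian square from $E|_{\Gamma'}\to\Gamma'$ to $\tilde{\mathbb V}_\lambda\to\mathbb V_\lambda$ extends to one from $E\to\Gamma$.

**Step 1: universes.** We choose inaccessibles $\lambda_0<\lambda_1<\cdots$ as we go, each larger than everything constructed before it. An *$i$-fibration* is a fibration with $\lambda_i$-small fibres that is a homotopy pullback of $y(u_i)$.

By (E4), univalence and full faithfulness of $y$, the classifying map $yU_i\to\mathbb V_{\lambda_i}$ is objectwise equivalent to an inclusion of components. Let $V_i\subseteq\mathbb V_{\lambda_i}$ consist of those components. The inclusion is a fibration, because trivial cofibrations are objectwise bijective on components.

Thus $V_i$ is fibrant and equivalent to $yU_i$. It carries a univalent $i$-fibration $\tilde V_i\to V_i$, which satisfies realignment for $i$-fibrations. This description also shows that being a homotopy pullback of $y(u_i)$ can be checked over representables.

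Choose a map $V_i\to V_{i+1}$ classifying $\tilde V_i$. Factor it as a monomorphism followed by a trivial fibration, and replace $V_{i+1}$ by the middle object. This preserves the properties above, so we may assume that $V_0\subseteq V_1\subseteq\cdots$. The union $\tilde V\to V$ is a fibration, since successive realignments exhibit it as a pullback of a larger universe. It is representable.

Our category with attributes has base $\mathcal M$ and
$$\mathrm{Ty}(\Gamma)=\bigcup_i\mathcal M(\Gamma,V_i),$$
with context extension given by pulling back $\tilde V$. By (E4), $V_i\to1$ is an $(i+1)$-fibration. A classifying map for it interprets $\mathcal U_i$.

**Step 2: strictness.** We use Voevodsky's method of universal instances [KL3, §1.4], with realignment to obtain cumulativity as in [GSS].

For each rule, the premises whose types lie in $V_i$ are represented by an object $\Gamma_i$ of $\mathcal M$, and $\Gamma_i\subseteq\Gamma_{i+1}$. It suffices to interpret the rule once over $\Gamma_\infty=\bigcup_i\Gamma_i$. All other instances are then defined by substitution, and so are strictly stable.

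For a formation rule, it suffices to give a fibration over $\Gamma_\infty$ that restricts to an $i$-fibration over each $\Gamma_i$. Call such a fibration *graded*. Successive realignments classify it by a map $\Gamma_\infty\to V$ sending $\Gamma_i$ into $V_i$. The universes are then strictly and cumulatively closed under the type former.

The usual constructions of $1$, $\Sigma$, $\Pi$ and identity types are graded, by (E3) and the preservation properties of $y$. Function extensionality is inherited from $\mathcal M$, and each $V_i$ is univalent. Resizing holds because, by (E5), the types of propositions in all the $V_i$ represent the same presheaf of subobjects on $\mathcal C$.

**Step 3: inductive types up to homotopy.** Consider one of $0$, $+$, pushouts, $\mathbb N$ and W. Let $\Gamma_\infty$ be the universal context of its formation rule. For $\Gamma\to\Gamma_\infty$, let $\mathrm{Alg}(\Gamma)$ be the $\infty$-category of representable maps $E\to\Gamma$ equipped with the constructors.

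- In the first three cases, this means a map $L\to E$ over $\Gamma$. Here $L$ is $\emptyset$, or $A\sqcup B$, or the double mapping cylinder of $A\leftarrow C\to B$.
- In the last two cases, it means a map $\Phi E\to E$ over $\Gamma$. Here $\Phi E$ is $\Gamma\sqcup E$ or $\sum_{a:A}E^{B(a)}$.

The strict constructions $L$ and $\Phi$ commute with base change. On fibrations they compute their $\infty$-categorical counterparts.

If $\Gamma=yX$, then (E1) and (E2) give an initial object of $\mathrm{Alg}(\Gamma)$, stable under change of $X$. In general, descent in $\widehat{\mathcal C}$ gives $\mathrm{Alg}(\Gamma)\simeq\lim_{yX\to\Gamma}\mathrm{Alg}(yX)$. So $\mathrm{Alg}(\Gamma_\infty)$ has an initial object $H$ that stays initial after every base change.

By (E3) and univalence, $H$ is classified by a map of sequences $(\Gamma_i)\to(V_i)$ in $\widehat{\mathcal C}$. The source is a sequence of cofibrations and the target consists of fibrant objects, so this map has a strict representative. We may therefore take $H$ to be a graded fibration. Since all objects are cofibrant, its constructors are represented by maps in $\mathcal M$.

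It remains to obtain judgmental computation rules. For $X\to H$, let $X^+\to H$ be its partial map classifier in the 1-topos $\mathcal M/H$. The map $X\to X^+$ is a monomorphism. The map $X^+\to H$ lifts against all monomorphisms, so it is a trivial fibration. This construction commutes with base change and preserves $\lambda_i$-smallness.

**Step 4: $0$, $+$ and pushouts.** Interpret the type by $H'=L^+$. This is a graded fibration equivalent to $H$, and $L\to H'$ is a cofibration.

After any base change, let $E\to H'$ be a representable fibration. Restriction
$$\mathrm{Map}_{H'}(H',E)\to\mathrm{Map}_{H'}(L,E)$$
is a Kan fibration, and it is an equivalence by initiality. So every section over $L$ extends strictly to $H'$. This gives the eliminator, with judgmental computation on points.

For pushouts, the cylinder in $L$ gives the path constructor. Simplicial paths lying over a given path are equivalent to dependent paths defined by transport, compatibly with applying sections, by path induction. This gives the propositional computation rule on paths, as in [LS].

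**Step 5: $\mathbb N$ and W.** Call a *structured object* a strict map of $\Phi$-algebras $X\to H$ together with a retraction $X^+\to X$ over $H$. These are the algebras for the accessible pointed endofunctor $X\mapsto X^+\sqcup\Phi X$ of $\mathcal M/H$. Kelly's transfinite construction [Kel] gives an initial structured object $H'$. Write $\alpha$ for its $\Phi$-algebra structure.

The construction uses only colimits and this endofunctor, so it commutes with base change. Over a single element of $\Gamma_i$, all the data are $\lambda_i$-small. There the endofunctor preserves $\lambda_i$-small objects, and it preserves $\mu$-filtered colimits for some regular $\mu<\lambda_i$. Hence $H'$ has $\lambda_i$-small fibres over $\Gamma_i$.

The map $H'\to H$ is a retract of $(H')^+\to H$, so it is a trivial fibration. Thus $H'$ is graded, and it is initial in $\mathrm{Alg}$ after every base change. We interpret the type by $H'$.

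After base change, the premises of the elimination rule give a representable fibration $p:E\to H'$ that is a strict map of $\Phi$-algebras. We need a section of $p$ that is also a strict algebra map.

Mapping spaces in $\mathrm{Alg}$ consist of a map together with a homotopy relating the algebra structures. Composition with $p$ is a Kan fibration from the space of algebra maps $H'\to E$ to the space of algebra maps $H'\to H'$. Both spaces are contractible. Lifting the identity gives a section $f$ of $p$ and a homotopy $\alpha_E\circ\Phi f\sim f\circ\alpha$ over $H'$.

Let $E'$ be the object of pairs consisting of $e\in E$ and a path from $e$ to $fp(e)$ in the fibre of $p$. Let $q:E'\to E$ be the projection. Then $pq$ is a trivial fibration, and $q\sim fpq$ over $H'$. Since $\Phi$ is a simplicial functor, there are homotopies over $H'$
$$\alpha_E\circ\Phi q\;\sim\;\alpha_E\circ\Phi f\circ\Phi(pq)\;\sim\;f\circ\alpha\circ\Phi(pq)\;=\;fp\circ\alpha_E\circ\Phi q .$$
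Their composite defines a map $\Phi E'\to E'$ making $q$ a strict algebra map.

Now lift the monomorphism $E'\to(E')^+$ against the trivial fibration $pq$. This gives a retraction $(E')^+\to E'$ lying over the retraction $(H')^+\to H'$. So $pq$ is a morphism of structured objects. By initiality of $H'$, it has a section $s$ that is a morphism of structured objects. The map $qs$ is the required eliminator. ∎

## 7. Proofs of the main results

Apply Proposition 6.1 to $\mathcal N$. Slicing this model over $e_m$ gives a model in $\mathcal E_m$, by Proposition 5.2(2). Write $[\![S]\!]_m\in\mathcal E_m$ for the interpretation there of a closed type $S$. It is the $m$-th component of the interpretation in $\mathcal N$. Proposition 5.2(3) gives:
$$\text{for every closed type }S,\qquad\theta_{[\![S]\!]_m}=0\quad\text{for all sufficiently large }m.\tag{4}$$

**Proof of Theorem C.** If $D^{\mathrm{cat}}$ is a pullback of a simplicial object over $[\![S]\!]_m$, then $\theta_{[\![S]\!]_m}\ne0$ by Proposition 4.3 and Lemma 4.2. By (4), this happens for only finitely many $m$. ∎

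In the context $\mathrm{SST}_n$, the total spaces $\sum_{M_k}A_k$ form a Reedy fibrant diagram with matching objects $M_k$. Its interpretation is a diagram
$$\mathbf A^n:\Delta_{+,\le n}^{\mathrm{op}}\to(\mathcal E_m)_{/[\![\mathrm{SST}_n]\!]_m}.$$

**Lemma 7.1.** *For any object $\Gamma\in\mathcal E_m$, every $\Delta_{+,\le n}^{\mathrm{op}}$-diagram $D$ of level $0$ objects over $\Gamma$ is a pullback of $\mathbf A^n$.*

*Proof.* Use induction on $n$, starting from $\mathrm{SST}_{-1}=1$. Suppose that $D_{<n}\simeq\chi^*\mathbf A^{n-1}$. The matching objects of a Reedy fibrant diagram are homotopy limits, so $M_nD\simeq\chi^*[\![M_n]\!]_m$.

The diagram $D$ is determined by $D_{<n}$ together with the map $D_n\to M_nD$. This map has level $0$, so it is classified by a map $M_nD\to U_0$. By the interpretation of $\Sigma$ and $\Pi$, that is a lift of $\chi$ to $[\![\mathrm{SST}_n]\!]_m$. The diagram $\mathbf A^n$ pulls back along this lift to $D$. ∎

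**Proof of Theorem A.** Suppose that $n\ge1$ and that $\|\mathrm{SST}_n\lhd S\|$ has a closed term. Put $m=n+1$.

By the universal property of truncation, $[\![\mathrm{SST}_n\lhd S]\!]_m\to1$ is an effective epimorphism in $\mathcal E_m$. The terminal object is representable, so this map has a section. We obtain maps
$$[\![\mathrm{SST}_n]\!]_m\xrightarrow{\ i\ }[\![S]\!]_m\xrightarrow{\ r\ }[\![\mathrm{SST}_n]\!]_m,\qquad ri\simeq\mathrm{id}.$$
By Lemma 7.1, there is a map $\chi:Z\to[\![\mathrm{SST}_n]\!]_m$ with
$$D^{\mathrm{ss}}\simeq\chi^*\mathbf A^n\simeq(i\chi)^*(r^*\mathbf A^n).$$
So the obstructed diagram $D^{\mathrm{ss}}$ is pulled back from $[\![S]\!]_m$. Lemma 4.2 gives $\theta_{[\![S]\!]_{n+1}}\ne0$. By (4), this holds for only finitely many $n$. ∎

**Proof of Corollary B.** For part 1, take $S=\sum_{k:\mathbb N}F(k)$. The type $\mathrm{SST}_n$ has a point, given by taking every family to be constantly $1$. Since $\mathbb N$ has decidable equality, an equivalence $F(n)\simeq\mathrm{SST}_n$ makes $\mathrm{SST}_n$ a retract of $S$: send all other summands to this point. Now apply Theorem A.

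Part 2 is immediate from Theorem A. It applies to any type of untruncated semi-simplicial types that supports truncation and extension by constant families, since extension is a section of truncation.

For part 3, each $\mathrm{SST}_n$ is built from $1$, $\Sigma$, $\Pi$ and $\mathcal U_0$. By the argument for part 1, each would be a retract of $\sum_{k:\mathbb N}I(k)$. This contradicts Theorem A. ∎
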